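\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Poincar\'e series and rigidity of negatively curved metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on every closed negatively curved surface and for almost every pair of points, the unlabelled set of lengths of the geodesic arcs joining the two points determines the surface up to isometry. The same holds in all dimensions among real-analytic manifolds. For smooth metrics in any dimension, these lengths determine the dimension, the volume and the Taylor series of the metric at both points. Under strict quarter pinching they also determine the fundamental group and the marked length spectrum. The metric is never assumed to be generic, and a null set of pairs has to be excluded in general.
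\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n\geqslant 2$ with negative sectional curvature. Two distinct points $x,y\in X$ are joined by exactly one geodesic in each homotopy class of paths. We write
$$\cL_g(x,y)\subset(0,+\infty)$$
for the set of lengths of these arcs. We record neither the homotopy class which produces a given length nor the number of classes which do so. Thus $\cL_g(x,y)$ is the set of exponents of the Poincar\'e series
$$\cN_g(x,y,s):=\sum_{\gamma:\,x\to y}e^{-s\ell(\gamma)}.$$

How much of $(X,g)$ can be read from this sequence of real numbers? Its growth is governed by the topological entropy, by the work of Margulis~\cite{Mar}. In constant curvature, Huber expressed the series through the Laplacian~\cite{Hub}. Dang and Rivi\`ere~\cite{DR} continued $\cN_g$ meromorphically in variable curvature and discovered that $\cN_g(x,y,0)=1/\chi(X)$ on an oriented surface. Hence the Poincar\'e series knows the genus. Chaubet treated surfaces with boundary~\cite{Ch}. This approach rests on a description of the Pollicott--Ruelle resonant states at $0$, whose number already depends on the metric in dimension three~\cite{CDDP}.

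We prove by a different method that, for almost every position of the two points, the lengths determine far more than the Euler characteristic.

\subsection{The case of surfaces}

We call \emph{competitor} of $(X,g,x,y)$ any quadruple $(X',g',x',y')$, where $(X',g')$ is a smooth closed connected negatively curved manifold of any dimension, $x'\neq y'$, and
$$\cL_{g'}(x',y')=\cL_g(x,y).$$
A competitor is \emph{trivial} if some isometry $X'\to X$ sends $\{x',y'\}$ to $\{x,y\}$.

\begin{theo}\label{t:surface}
Let $(X,g)$ be a smooth closed connected surface with negative curvature. For Lebesgue almost every $(x,y)\in X\times X$, all competitors of $(X,g,x,y)$ are trivial. In particular, for such a pair,
$$\boxed{\cN_{g'}(x',y',\cdot)=\cN_g(x,y,\cdot)\ \Longrightarrow\ (X',g')\ \text{is isometric to}\ (X,g).}$$
\end{theo}

The theorem applies to \emph{every} metric $g$, including those of Vign\'eras~\cite{Vi} and Sunada~\cite{Su}, which are not determined by the lengths of their closed geodesics. Nothing generic is asked of $g'$, $x'$ or $y'$, and $g'$ need not be close to $g$. The words ``almost every'' cannot be removed, even for hyperbolic surfaces of genus two: see Appendix~\ref{a:example}.

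\subsection{Higher dimensions}

The full conclusion persists in the analytic category.

\begin{theo}\label{t:analytic}
Let $(X,g)$ be a real-analytic closed connected manifold of dimension $n\geqslant2$ with negative curvature. For almost every $(x,y)$, all real-analytic competitors of $(X,g,x,y)$ are trivial.
\end{theo}

For smooth metrics, we recover the topology and the marking under a pinching condition which is imposed on $g$ only.

\begin{theo}\label{t:pinched}
Let $(X,g)$ be a smooth closed connected manifold with sectional curvatures in $[-b^2,-a^2]$, where $0<a\leqslant b<2a$. For almost every $(x,y)$ and every competitor $(X',g',x',y')$, there is an isomorphism $\pi_1(X')\to\pi_1(X)$ preserving the lengths of closed geodesics. In particular $X'$ is homotopy equivalent to $X$ and $\chi(X')=\chi(X)$. If $g$ has constant curvature, the competitor is trivial.
\end{theo}

These three statements are deduced from the next one, which holds without any additional assumption. It says that the lengths determine the directions of all the arcs at their endpoints, and even the way in which each length varies, to infinite order, when the endpoints move.

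\begin{theo}\label{t:jets}
Let $(X,g)$ be a smooth closed connected manifold with negative curvature. For almost every $(x,y)$ and every competitor $(X',g',x',y')$, the manifolds $X$ and $X'$ have the same dimension and the same volume. Moreover, after possibly exchanging $x'$ and $y'$, there are linear isometries
$$A:T_{x'}X'\to T_xX,\qquad B:T_{y'}X'\to T_yX$$
and a bijection between the arcs from $x'$ to $y'$ and the arcs from $x$ to $y$ such that, in normal coordinates identified by $A$ and $B$:
\begin{enumerate}
\item the Taylor series of $g'$ at $x'$ and $y'$ are those of $g$ at $x$ and $y$;
\item the lengths of two corresponding arcs, as functions of their endpoints, have the same Taylor series.
\end{enumerate}
\end{theo}

Here is the idea of the proof. A single equality of sets cannot be differentiated. However, for almost every pair $(x,y)$, each competitor is a limit of competitors of many nearby pairs. This follows from Lebesgue's density theorem and from the separability of the space of metrics. For almost every pair the lengths are also exponentially separated, so they can be followed from one competitor to the next. We may then differentiate in $(x,y)$. The derivatives are bounded independently of the length of the arc, whereas a nontrivial variation of $g'$ would change the lengths of some long arcs by an unbounded amount. So the competitor can only respond by moving $x'$ and $y'$.

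\subsection{Perspectives and related results}

The marked length spectrum determines a negatively curved surface, by theorems of Otal~\cite{Ot} and Croke~\cite{Cr}. Burns and Katok~\cite{BK} conjectured the same in all dimensions. Hamenst\"adt~\cite{Ha} proved this when one metric is locally symmetric, and Guillarmou and Lefeuvre~\cite{GL} proved it for nearby metrics. We use the theorems of Otal, Croke and Hamenst\"adt at the very end, once the marking has been recovered.

For the unmarked spectrum of closed geodesics, DeWitt, Durham, Marshall Reber and O'Hare~\cite{DDMO} recently obtained local rigidity at metrics with exponentially separated lengths, by means of a finite Liv\v{s}ic theorem. This is the closest earlier work. Section~\ref{s:stability} and the first step of the proof of Proposition~\ref{p:main} are versions, for arcs, of their principle that short orbits control a perturbation and that separation preserves labels. Separation of closed lengths is prevalent in finite regularity~\cite{DK}, but fails for Baire generic metrics~\cite{DJ}. Humbert~\cite{Hum} proved local unmarked rigidity of hyperbolic surfaces. For arcs, separation can be obtained by moving the endpoints alone. Our main new step is the differentiation argument, which turns a local stability estimate into a global statement.

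Several related problems have been studied. Orthospectra of hyperbolic surfaces with boundary are considered in~\cite{MM}. Distance data measured on an open set are used in~\cite{LS}. Generic Euclidean configurations are recovered from unlabelled lengths in~\cite{BoKe,GGTZ}, where algebraic geometry plays the part taken here by the density theorem.

Two limitations should be stated. In dimension $n\geqslant3$ we do not recover the fundamental group of every smooth negatively curved manifold: our argument requires analyticity or the bunching condition of \S\ref{ss:bunching}. Also, we obtain an isometry in Theorem~\ref{t:pinched} only in the cases where the Burns--Katok conjecture is available.

\subsection*{Organization of the article}

Section~\ref{s:density} contains the measure-theoretic lemma. Section~\ref{s:background} gathers estimates on geodesic arcs and proves exponential separation. In Section~\ref{s:stability} we control a perturbation by its effect on short arcs. Theorem~\ref{t:jets} is proved in Section~\ref{s:jets}, and the other three theorems in Section~\ref{s:global}. Appendix~\ref{a:example} describes exceptional pairs.

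\subsection*{Conventions}

We denote by $\tX$ the universal cover, by $\Gamma$ its deck group and by $d$ its distance. The curvature lies in $[-b^2,-a^2]$ for some $0<a\leqslant b$. Points of $X$ and chosen lifts carry the same name. For $z=(x,y)\in\tX^2$ with $x\notin\Gamma y$, we set
$$\ell_\gamma(z):=d(x,\gamma y),\qquad\text{so that}\qquad\cL_g(z)=\{\ell_\gamma(z):\gamma\in\Gamma\}.$$
We write $\ell_\gamma$ when $z$ is fixed. Objects attached to a competitor are primed. Positive constants $c,C$ may change from line to line.

\section{A fundamental density lemma}\label{s:density}

\begin{lemm}\label{l:density}
Almost every $z\in\tX^2$ has the following property. Let $(X',g',x',y')$ be a competitor of $(X,g,z)$ and let $\mathcal U$ be a $\cC^\infty$ neighborhood of $g'$. Then the set
$$E:=\left\{u\in T_z\tX^2:\ \cL_g(\exp_zu)=\cL_{g''}(x',y')\ \text{for some}\ g''\in\mathcal U\right\}$$
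satisfies
\begin{equation}\label{e:density}
\forall u\in T_z\tX^2,\qquad\operatorname{dist}(\delta u,E)=o(\delta)\quad\text{as}\ \delta\to0^+.
\end{equation}
\end{lemm}

\begin{proof}
Up to diffeomorphism there are countably many triples $(X',x',y')$ with $x'\neq y'$. For each of them, choose a countable basis of the $\cC^\infty$ topology on negatively curved metrics. For each basic open set $\mathcal V$, let $F_{\mathcal V}\subset\tX^2$ be the closure of
$$\{z:\ \cL_g(z)=\cL_{g''}(x',y')\ \text{for some}\ g''\in\mathcal V\}.$$
Discard the points of $F_{\mathcal V}$ which are not Lebesgue density points of $F_{\mathcal V}$. The union of all discarded sets is null.

Let $z$ be outside this union, let $g'$ and $\mathcal U$ be as in the statement, and choose $\mathcal V$ with $g'\in\mathcal V\subset\mathcal U$. Then $z\in F_{\mathcal V}$, so $z$ is a density point of $F_{\mathcal V}$. If~\eqref{e:density} failed, this set would miss a ball of radius $c\delta$ at distance $\cO(\delta)$ from $z$, for arbitrarily small $\delta$. This is impossible.
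\end{proof}

\section{Background on geodesic arcs}\label{s:background}

\subsection{First properties}

Let $v_\gamma\in S_x\tX$ be the unit vector pointing to $\gamma y$, and let $w_\gamma\in S_y\tX$ be the one pointing to $\gamma^{-1}x$. The first variation formula reads
\begin{equation}\label{e:gradient}
\nabla\ell_\gamma(z)=-(v_\gamma,w_\gamma).
\end{equation}
We use the following classical facts.
\begin{itemize}
\item[(F1)] The pairs $(v_\gamma,w_\gamma)$ are dense in $S_x\tX\times S_y\tX$. Indeed, the pairs of endpoints of axes are dense in $\partial\tX\times\partial\tX$, and one may take powers.
\item[(F2)] If two geodesic segments have corresponding endpoints within distance $R$, then their unit tangent vectors are $C_Re^{-at}$ apart at distance $t$ from the nearest end.
\item[(F3)] If two segments of length at least $1$ share one endpoint, and the other endpoints are at distance $\eta\leqslant R$, then the integrals of $f\in\cC^1(SX)$ along them differ by at most $C_R\,\eta\|f\|_{\cC^1}$.
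\end{itemize}
The last two facts follow from the exponential growth of Jacobi fields.

\begin{lemm}\label{l:derivatives}
For all $k\geqslant1$ and $r_0>0$, the tensor $\nabla^kd$ is bounded on $\{d\geqslant r_0\}\subset\tX^2$.
\end{lemm}

\begin{proof}
Set $r=d(x,\cdot)$ and $\nu=\nabla r$. On $\{r\geqslant r_0/2\}$, the Hessian $S$ of $r$ satisfies $a\leqslant S\leqslant C$ on $\nu^\perp$. Let $k\geqslant3$ and assume that the derivatives of orders $1,\dots,k-1$ are bounded. The tensor $W=\nabla^kr$ is then symmetric up to bounded terms. Differentiating $|\nabla r|^2=1$ exactly $k-1$ times shows that the components of $W$ with an entry $\nu$ are bounded. Differentiating $k$ times shows that
$$(\nabla_\nu W)(e_1,\dots,e_k)+\sum_iW(e_1,\dots,Se_i,\dots,e_k)$$
is bounded for unit vectors $e_i$. Hence the restriction $W^\perp$ of $W$ to $\nu^\perp$ obeys $\partial_r|W^\perp|\leqslant-ka|W^\perp|+C$. It is therefore bounded, uniformly in $x$ by cocompactness.

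This treats each variable separately. Mixed derivatives are bounded by interior elliptic estimates for $\Delta_x^k+\Delta_y^k$, applied on small balls to $d$ minus a constant.
\end{proof}

\subsection{Exponential separation}

\begin{lemm}\label{l:separation}
There is $\kappa>0$ such that, for almost every $z$, one can find $c>0$ with
\begin{equation}\label{e:separation}
\forall\gamma_1\neq\gamma_2,\qquad|\ell_{\gamma_1}(z)-\ell_{\gamma_2}(z)|\geqslant c\,e^{-\kappa\ell_{\gamma_1}(z)}.
\end{equation}
\end{lemm}

\begin{proof}
Work in a small closed ball of $\tX^2$ on which $x\notin\Gamma y$. Consider $\gamma_1\neq\gamma_2$ whose lengths are at most $T$ somewhere in this ball. There are $\cO(e^{2(n-1)bT})$ such pairs.

The function $f=\ell_{\gamma_1}-\ell_{\gamma_2}$ has uniformly bounded Hessian. Since $d(\gamma_1y,\gamma_2y)\geqslant2\operatorname{inj}(X)$, wherever $|f|\leqslant\operatorname{inj}(X)$ the geodesics directed by $v_{\gamma_1}$ and $v_{\gamma_2}$ are at least $\operatorname{inj}(X)$ apart at time $\ell_{\gamma_1}$. At such a point Rauch comparison gives
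$$|\nabla f|\geqslant|v_{\gamma_1}-v_{\gamma_2}|\geqslant ce^{-bT}.$$
Cut the ball into cubes whose side is a small multiple of $e^{-bT}$. In a cube meeting $\{|f|\leqslant e^{-\kappa T}\}$, with $T$ large, some partial derivative of $f$ has modulus at least $ce^{-bT}$ throughout. By Fubini's theorem, this set has measure $\cO(e^{(2b-\kappa)T})$.

Take $\kappa=2nb+1$, sum over pairs and over integers $T$, and apply the Borel--Cantelli lemma.
\end{proof}

\begin{defi}
A pair $z=(x,y)$ with $x\notin\Gamma y$ is \emph{typical} if it satisfies the conclusions of Lemmas~\ref{l:density} and~\ref{l:separation}.
\end{defi}

All our theorems will be proved for every typical pair.

\section{Stability from short arcs}\label{s:stability}

In this section $z=(x,y)$ is any fixed pair with $x\notin\Gamma y$. The results will be applied to the competitor.

\subsection{Perturbations}

A \emph{perturbation} is a pair $p=(h,\xi)$, where $h$ is a divergence-free symmetric $2$-tensor on $(X,g)$ and $\xi=(\xi_1,\xi_2)\in T_z\tX^2$. We identify $\xi$ with $(0,\xi)$ and put $\|p\|_k=\|h\|_{\cC^k}+|\xi|$. Set
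$$\ell_\gamma[p]:=d_{g+h}(\exp_x\xi_1,\gamma\exp_y\xi_2),\qquad
Ip(\gamma):=\frac12\int_{[x,\gamma y]}h(\dot c,\dot c)\,dt+\langle\nabla\ell_\gamma(z),\xi\rangle,$$
the first quantity being defined for small $p$. For a function $f$ on $\Gamma$, we write
$$|f|_T:=\max\{|f(\gamma)|/\ell_\gamma:\ \ell_\gamma\leqslant T\}.$$

We need two published results on closed negatively curved manifolds.

\smallskip
\noindent\emph{The solenoidal gauge} (\cite{Eb,CDS}, \cite[\S4]{GL}). For every $k$, each metric close to $g$ in $\cC^\infty$ has a pullback $g+h$, by a diffeomorphism of class $\cC^{k+1}$, with $h$ divergence-free. As the metric tends to $g$, the diffeomorphism tends to the identity and $\|h\|_{\cC^k}\to0$.

\smallskip
\noindent\emph{Stability of the X-ray transform} (\cite{GL}; see also~\cite{GoL}, and~\cite{CS} for injectivity). Let $m(h)$ be the supremum of $\ell(c)^{-1}|\int_ch(\dot c,\dot c)\,dt|$ over closed geodesics $c$. There are $\theta\in(0,1)$ and $C$ such that every divergence-free $h$ of class $\cC^1$ satisfies
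\begin{equation}\label{e:GL}
\|h\|_{\cC^0}\leqslant C\,m(h)^\theta\,\|h\|_{\cC^1}^{1-\theta}.
\end{equation}
In~\cite{GL} the left-hand side is a Sobolev norm of negative order. The form~\eqref{e:GL} follows by interpolating that norm with the $\cC^1$ norm.

\begin{lemm}\label{l:taylor}
If $\zeta\in T_z\tX^2$ and $|\zeta|+\|p\|_3$ is small, then for every $\gamma$,
$$\left|\ell_\gamma[\zeta+p]-\ell_\gamma[\zeta]-Ip(\gamma)\right|\leqslant C\ell_\gamma\,(|\zeta|+\|p\|_1)\,\|p\|_1.$$
In particular $|\ell_\gamma[p]-\ell_\gamma|\leqslant C\ell_\gamma\|p\|_1$.
\end{lemm}

\begin{proof}
Put $\eta=|\zeta|+\|p\|_1$. For $0\leqslant s\leqslant1$ the metric $g+sh$ is negatively curved. Let $c_s$ be its geodesic realizing $\ell_\gamma[\zeta+sp]$. For the metric $g$, this curve has geodesic curvature $\cO(\eta)$, and its endpoints are $\cO(\eta)$-close to $x$ and $\gamma y$.

Let $r$ be the distance from $c_s$ to the line through $x$ and $\gamma y$. At a positive interior maximum of $r$, Hessian comparison gives $a\tanh(ar)\leqslant C\eta$. Thus $r=\cO(\eta)$ everywhere. Using the curvature bound on subintervals of fixed length, we find that $c_s$ is $\cO(\eta)$-close to $[x,\gamma y]$ in the $\cC^1$ sense. The first variation formula now gives
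$$\frac{d}{ds}\ell_\gamma[\zeta+sp]=Ip(\gamma)+\cO(\ell_\gamma\,\eta\,\|p\|_1),$$
and we integrate in $s$.
\end{proof}

\subsection{From short arcs to closed geodesics}

\begin{lemm}\label{l:livsic}
There are $T_0$ and $C$ such that, for $T\geqslant T_0$ and $p=(h,\xi)$,
$$m(h)\leqslant C\left(|Ip|_T+e^{-aT/6}\|p\|_1\right).$$
\end{lemm}

\begin{proof}
Choose a vector field $Z$ on $X$ with $Z(x)=\xi_1$, $Z(y)=\xi_2$ and $\|Z\|_{\cC^2}\leqslant C|\xi|$. Let $F(q_1,q_2)$ be the integral along $[q_1,q_2]$ of
$$f(v)=\tfrac12h(v,v)+\langle\nabla_vZ,v\rangle.$$
Then $F(x,\gamma y)=Ip(\gamma)$, and $f$ has the same integrals as $h/2$ on closed geodesics.

Let $c:\IR\to\tX$ lift a closed geodesic and put $\tau=T/3$. Choose $x_j\in\Gamma x$ and $y_j\in\Gamma y$ within $\operatorname{diam}X$ of $c(j\tau)$. We claim that, for $j\geqslant1$,
$$F(x_0,y_{j+2})-F(x_0,y_{j+1})=F(x_j,y_{j+2})-F(x_j,y_{j+1})+\cO\big(e^{-a\tau/2}\|p\|_1\big).$$
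By (F2), the four segments pass within $Ce^{-a\tau/2}$ of $c((j+\frac12)\tau)$. Cut them there. The eight pieces form four pairs, each with a common endpoint and with opposite signs. So (F3) proves the claim.

For large $T$, the two segments on the right have length at most $T$. Each of them therefore contributes at most $T|Ip|_T$. Sum over $1\leqslant j\leqslant J$, divide by $J\tau$ and let $J\to\infty$. By (F3), the left-hand side tends to the mean of $f$ on the closed geodesic.
\end{proof}

\subsection{The linear estimate}

\begin{prop}\label{p:linear}
There is $T_0$ such that, for all $\eps\in(0,1)$ and $K>0$, one can find $k\geqslant3$ and $C$ for which
\begin{equation}\label{e:linear}
\boxed{\|p\|_1\leqslant C\left(|Ip|_T^{1-\eps}\,\|p\|_k^{\eps}+e^{-KT}\|p\|_k\right)}
\end{equation}
for every $T\geqslant T_0$ and every perturbation $p$ of class $\cC^k$.
\end{prop}

\begin{proof}
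Write $N=\|p\|_1$, $M=\|p\|_k$ and $\eta=|Ip|_T+e^{-aT/6}N$. Note that $\eta\leqslant CN$. Lemma~\ref{l:livsic} and~\eqref{e:GL} give $\|h\|_{\cC^0}\leqslant C\eta^\theta N^{1-\theta}$.

By (F1), we may enlarge $T_0$ so that the vectors $\nabla\ell_\gamma(z)$ with $\ell_\gamma\leqslant T_0$ span $T_z\tX^2$. Then $|\xi|\leqslant C(|Ip|_T+\|h\|_{\cC^0})$, whence $\|p\|_0\leqslant C\eta^\theta N^{1-\theta}$. The interpolation inequality $N^k\leqslant C\|p\|_0^{k-1}M$ yields
$$N^{1+\mu}\leqslant C\eta^\mu M,\qquad\mu=\theta(k-1).$$
If $\eta\leqslant2|Ip|_T$, then $N\leqslant C|Ip|_T^{\mu/(1+\mu)}M^{1/(1+\mu)}$. Otherwise $N\leqslant Ce^{-a\mu T/6}M$. Since $|Ip|_T\leqslant CM$, it suffices to take $k$ so large that $1/(1+\mu)\leqslant\eps$ and $a\mu/6\geqslant K$.
\end{proof}

\section{Proof of Theorem~\ref{t:jets}}\label{s:jets}

Fix a typical pair $z$ and a competitor $(X',g',z')$. By~\eqref{e:separation} the numbers $\ell_\gamma$ are distinct. There is thus a unique map $\sigma:\Gamma'\to\Gamma$, necessarily onto, such that
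$$\ell'_\beta=\ell_{\sigma(\beta)}.$$
We use Section~\ref{s:stability} on $(X',g',z')$. In particular $I$, $|\cdot|_T$ and $\|\cdot\|_k$ now refer to the competitor. On $X$ only the points move, and we write $\ell_\gamma[u]=\ell_\gamma(\exp_zu)$.

\subsection{Differentiating the set of lengths}

\begin{prop}\label{p:main}
There is a formal power series $\Psi:T_z\tX^2\to T_{z'}\tX'^2$ without constant term whose truncations $\Psi_r$ at degree $r$ satisfy
\begin{equation}\label{e:induction}
\sup_{\beta\in\Gamma'}\left|\ell_{\sigma(\beta)}[u]-\ell'_\beta[\Psi_r(u)]\right|=\cO(|u|^{r+1})\quad\text{as}\ u\to0.
\end{equation}
\end{prop}

\begin{proof}
We start from $\Psi_0=0$. Let $r\geqslant1$ and suppose that $\Psi_{r-1}$ has been constructed. By Lemma~\ref{l:derivatives},
\begin{equation}\label{e:defect}
\ell_{\sigma(\beta)}[u]-\ell'_\beta[\Psi_{r-1}(u)]=f_\beta(u)+\cO(|u|^{r+1})
\end{equation}
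uniformly in $\beta$. Here $f_\beta$ is a homogeneous polynomial of degree $r$ whose coefficients are \emph{bounded} functions of $\beta$. We shall show that each of these coefficients has the form $\beta\mapsto\langle\nabla\ell'_\beta(z'),\xi\rangle$.

Set
$$\eps=\frac1{4r},\qquad c_0=\frac1{2\kappa+2},\qquad K=\frac{r+1}{c_0},$$
and let $k$ be given by Proposition~\ref{p:linear}. Fix a small $\eta>0$. Lemma~\ref{l:density} and the solenoidal gauge provide a set $E$ satisfying~\eqref{e:density} and, for each $u\in E$, a perturbation $p_u$ and a map $\sigma_u:\Gamma'\to\Gamma$ with
$$\|p_u\|_k\leqslant\eta,\qquad\ell'_\beta[p_u]=\ell_{\sigma_u(\beta)}[u]\quad\text{for all}\ \beta.$$
No regularity in $u$ is known or needed. For small nonzero $u\in E$, write
$$\delta=|u|,\qquad q_u=p_u-\Psi_{r-1}(u),\qquad N=\|q_u\|_1.$$
Then $\|q_u\|_k\leqslant\eta+C\delta\leqslant1$.

\medskip
\noindent\emph{Step 1: short arcs keep their labels.} Suppose that $\sigma_u=\sigma$ on $\{\ell'_\beta\leqslant T\}$ for some $T\geqslant T_0$. Lemma~\ref{l:taylor} and~\eqref{e:defect} give $|Iq_u|_T\leqslant C(\delta^r+\delta N+N^2)$. By~\eqref{e:linear},
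$$N\leqslant C\left(\delta^{r-1/4}+(\delta N)^{1-\eps}+N^{3/2}+e^{-KT}\right).$$
The term $CN^{3/2}$ is at most $N/4$ if $\eta$ and $\delta$ are small. If $C(\delta N)^{1-\eps}\geqslant N/4$, then $N\leqslant C\delta^{4r-1}$. In all cases,
\begin{equation}\label{e:bootstrap}
N\leqslant C\left(\delta^{r-1/4}+e^{-KT}\right).
\end{equation}

If $\sigma_u\neq\sigma$, choose $\beta$ of least length $t=\ell'_\beta$ with $\sigma_u(\beta)\neq\sigma(\beta)$. By~\eqref{e:separation} and Lemma~\ref{l:taylor},
$$ce^{-\kappa t}\leqslant\left|\ell'_\beta-\ell'_\beta[p_u]\right|+\left|\ell_{\sigma_u(\beta)}[u]-\ell_{\sigma_u(\beta)}\right|\leqslant Ct(N+\delta).$$
The constants do not depend on $\eta$. So $t$ is as large as we wish when $\eta$ and $\delta$ are small. Applying~\eqref{e:bootstrap} with $T=t-1$, we get
$$ce^{-\kappa t}\leqslant Ct\left(\delta^{3/4}+e^{-Kt}\right).$$
As $K\geqslant\kappa+1$ and $t$ is large, this forces $e^{-(\kappa+1)t}\leqslant\delta^{3/4}$. Hence $\sigma_u=\sigma$ up to the length
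$$T_\delta:=c_0\log(1/\delta).$$
Using~\eqref{e:bootstrap} with $T=T_\delta$, we obtain $N\leqslant C\delta^{r-1/4}$. In particular $(\delta+N)N\leqslant C\delta^{r+1/2}$. Lemma~\ref{l:taylor} and~\eqref{e:defect} now give
\begin{equation}\label{e:approx}
\left|Iq_u-f_\bullet(u)\right|_{T_\delta}\leqslant C\delta^{r+1/2}.
\end{equation}

\medskip
\noindent\emph{Step 2: passing to the limit.} Let $\phi(\beta)$ be the coefficient in $f_\beta$ of a fixed monomial. Choose nonzero vectors $u_1,\dots,u_J$ in the open unit ball such that evaluation at these vectors is an isomorphism from homogeneous polynomials of degree $r$ onto $\IR^J$. By~\eqref{e:density}, there are $u_{i,j}\in E$ with $e^ju_{i,j}\to u_i$ as the integer $j$ tends to infinity. For large $j$ we therefore have
$$\phi(\beta)=\sum_{i=1}^J\lambda_{i,j}f_\beta(u_{i,j}),\qquad|\lambda_{i,j}|\leqslant Ce^{rj},$$
with $\lambda_{i,j}$ independent of $\beta$. Put $Q_j=\sum_i\lambda_{i,j}q_{u_{i,j}}$. By~\eqref{e:approx},
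$$\|Q_j\|_k\leqslant Ce^{rj},\qquad|IQ_j-\phi|_{c_0j}\leqslant Ce^{-j/2}.$$
Apply~\eqref{e:linear} to $Q_{j+1}-Q_j$ with $T=c_0j$:
$$\|Q_{j+1}-Q_j\|_1\leqslant C\left(e^{-(1-\eps)j/2+\eps rj}+e^{-Kc_0j+rj}\right)\leqslant Ce^{-j/8}.$$
Thus $Q_j$ converges in $\cC^1$ to a perturbation $Q=(h,\xi)$, and $IQ=\phi$ on all of $\Gamma'$.

\medskip
\noindent\emph{Step 3: the metric does not move.} Let $c$ be the closed geodesic of some $\beta\neq e$. By (F3),
$$\phi(\beta^j)=IQ(\beta^j)=\frac j2\int_ch(\dot c,\dot c)\,dt+\cO(1)\qquad\text{as}\ j\to+\infty.$$
Since $\phi$ is bounded, the integral vanishes. So $m(h)=0$, and $h=0$ by~\eqref{e:GL}.

Doing this for every monomial, we find a homogeneous polynomial map $\Xi$ of degree $r$ with $f_\beta(u)=\langle\nabla\ell'_\beta(z'),\Xi(u)\rangle$ for all $\beta$. By Lemma~\ref{l:derivatives}, the map $\Psi_r=\Psi_{r-1}+\Xi$ satisfies~\eqref{e:induction}.
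\end{proof}

\subsection{The first order}

Let $n'=\dim X'$ and let $\Lambda$ be the transpose of $\Psi_1$. By~\eqref{e:gradient} and~\eqref{e:induction},
$$(v_{\sigma(\beta)},w_{\sigma(\beta)})=\Lambda(v'_\beta,w'_\beta).$$
Since $\sigma$ is onto, (F1) shows that $\Lambda$ maps the product of the unit spheres at $x',y'$ onto the product of the unit spheres at $x,y$. In particular $\Lambda$ is onto and $n'\geqslant n$.

Write the first component of $\Lambda(v,w)$ as $\Lambda_1v+\Lambda_2w$. It has norm one whenever $|v|=|w|=1$. Changing $w$ into $-w$, we see that $\Lambda_1v\perp\Lambda_2w$ and $|\Lambda_1v|^2+|\Lambda_2w|^2=1$. So $\Lambda_1$ and $\Lambda_2$ are multiples of isometric embeddings $\IR^{n'}\to\IR^n$ with orthogonal ranges. It follows that $n=n'$, that one of them is zero, and that the other one is an isometry.

The same applies to the second component. As $\Lambda$ is onto, the two components involve different variables. After possibly exchanging $x'$ and $y'$, we have isometries $A,B$ with
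\begin{equation}\label{e:directions}
\boxed{v_{\sigma(\beta)}=Av'_\beta,\qquad w_{\sigma(\beta)}=Bw'_\beta.}
\end{equation}
An arc is determined by its length and its initial direction. Hence $\sigma$ is a bijection.

\subsection{Higher orders}

Use normal coordinates, identified by $A$ and $B$, so that $\Psi_1=\operatorname{Id}$. Let $G_1(u,\zeta)$ and $G_2(u,\zeta)$ be the dual metrics of the two factors of $\tX^2$. We view them as formal series in $u$ whose coefficients are quadratic forms in the covector $\zeta=(\zeta_1,\zeta_2)$. Let $G_1',G_2'$ be the corresponding objects for $\tX'^2$, transported by $\Psi$. They agree with $G_1,G_2$ at $u=0$. The eikonal equation on both manifolds and~\eqref{e:induction} give
$$G_i\big(u,d_u\ell_\gamma[u]\big)=1=G_i'\big(u,d_u\ell_\gamma[u]\big)\qquad\text{for all}\ \gamma\in\Gamma.$$

Suppose that $G_1'-G_1$ has a first nonzero homogeneous term, of degree $j\geqslant1$ in $u$. By (F1), this term vanishes whenever $|\zeta_1|=|\zeta_2|=1$. It is thus equal to $\lambda(u)(|\zeta_1|^2-|\zeta_2|^2)$ for some polynomial $\lambda\neq0$. Since $G_1$ involves $\zeta_1$ only, the block matrix of $G_1'$ is
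$$\begin{pmatrix}\operatorname{Id}+\cO(|u|)&\cO(|u|^{j+1})\\ \cO(|u|^{j+1})&-\lambda(u)\operatorname{Id}+\cO(|u|^{j+1})\end{pmatrix}.$$
This matrix has rank $n$, so the Schur complement of its first block vanishes. That gives $\lambda=0$, a contradiction. Hence $G_1'=G_1$, and likewise $G_2'=G_2$.

Thus $\Psi$ is a formal isometry between the product metrics. It sends the formal geodesic $t\mapsto tu$ to the formal geodesic with the same initial vector. In normal coordinates this means that $\Psi=\operatorname{Id}$. Assertions (1) and (2) of Theorem~\ref{t:jets} follow.

\subsection{The volume}\label{ss:volume}

For $v\in S_x\tX$, let $J_v(t)$ be the differential at $v$ of the map $v\mapsto\exp_x(tv)$ from $S_x\tX$ to the sphere $S(x,t)$. Let $J_\gamma:v_\gamma^\perp\to w_\gamma^\perp$ be $J_{v_\gamma}(\ell_\gamma)$ followed by $d\gamma^{-1}$. The derivative of $v_\gamma$ with respect to $y$ equals $J_\gamma^{-1}$ on $w_\gamma^\perp$. So $J_\gamma$ can be read from the mixed Hessian of $\ell_\gamma$, and
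\begin{equation}\label{e:jacobi}
J_{\sigma(\beta)}=BJ'_\beta A^{-1}.
\end{equation}
The equality of volumes is then a consequence of the classical formula
$$\lim_{T\to\infty}\frac1T\sum_{\ell_\gamma\leqslant T}\frac1{|\det J_\gamma|}=\frac{\operatorname{vol}(\mathbb S^{n-1})}{\operatorname{vol}_g(X)}.$$
To check it, replace $y$ by a variable point in a small ball $U$ of radius $r$ about $y$, and integrate over $U$. By bounded distortion of Jacobians, each term changes by a factor $e^{\cO(r)}$ on $U$. The integrated sum equals $\int_0^T|\{v:\exp_x(tv)\in\Gamma U\}|\,dt$. Almost every $v\in S_x\tX$ is Birkhoff generic for the Liouville measure, by ergodicity and absolute continuity of the weak stable foliation. Letting $T\to\infty$ and then $r\to0$ gives the formula. This completes the proof of Theorem~\ref{t:jets}.\qed

\section{From Taylor series to global rigidity}\label{s:global}

We keep the notation of Section~\ref{s:jets}. So far $\sigma$ is only a bijection, and it remains to relate it to the group laws.

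\subsection{Proof of Theorem~\ref{t:analytic}}

The map $\Phi=\exp_x\circ A\circ\exp_{x'}^{-1}$ is an analytic diffeomorphism $\tX'\to\tX$. The analytic metrics $\Phi^*g$ and $g'$ have the same Taylor series at $x'$, so $\Phi$ is an isometry. By~\eqref{e:directions}, it sends $\beta y'$ to $\sigma(\beta)y$. Hence $\Phi_\beta:=\sigma(\beta)^{-1}\Phi\beta$ is an isometry sending $y'$ to $y$, and
$$\ell'_\beta=\ell_{\sigma(\beta)}\circ(\Phi\times\Phi_\beta)\quad\text{on}\ \tX'^2.$$
Compare the gradients and the mixed Hessians of both sides with~\eqref{e:directions} and~\eqref{e:jacobi}. We find that $d_{y'}\Phi_\beta$ agrees with $B$ on $w'_\beta$ and on its orthogonal complement.

So $\Phi_\beta$ does not depend on $\beta$, that is, $\Phi\beta\Phi^{-1}=\sigma(\beta)\sigma(e)^{-1}$. As $\sigma$ is a bijection, $\Phi\Gamma'\Phi^{-1}=\Gamma$. Thus $\Phi$ descends to an isometry $X'\to X$ sending $x'$ to $x$ and $y'$ to $y$.\qed

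\subsection{Bunched metrics}\label{ss:bunching}

Let $D_t(v)$ be the differential of the time $t$ geodesic flow on the unstable space at $v\in SX$. We say that $g$ is \emph{bunched} if, for some $c,C>0$,
$$\forall v\in SX,\ \forall t\geqslant0,\qquad\|D_t(v)\|\,\|D_t(v)^{-1}\|^2\leqslant Ce^{-ct}.$$
Every negatively curved surface is bunched, since the unstable spaces are lines. The metrics of Theorem~\ref{t:pinched} are bunched with $c=2a-b$.

The tangent spaces of the lifted spheres converge uniformly to the unstable spaces as the radius grows. Cutting $[s,t]$ into long intervals of fixed length, we deduce for a bunched metric that
\begin{equation}\label{e:bunching}
\|J_v(t)J_v(s)^{-1}\|\,\|J_v(s)J_v(t)^{-1}\|^2\leqslant Ce^{-c(t-s)},\qquad1\leqslant s\leqslant t.
\end{equation}

\begin{lemm}\label{l:transfer}
If $g$ is bunched, so is $g'$.
\end{lemm}

\begin{proof}
By~\eqref{e:jacobi} and~\eqref{e:bunching}, $\|J'_\beta\|\,\|J_\beta'^{-1}\|^2\leqslant Ce^{-c\ell'_\beta}$ for all $\beta$. Fix $\beta\neq e$. Let $M$ be the unstable monodromy of its closed geodesic, and let $\lambda_-\leqslant\lambda_+$ be its extreme unstable Lyapunov exponents.

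Up to bounded factors, $J'_{\beta^j}$ is a product of $j$ matrices, bounded together with their inverses. By (F2), all but a bounded number of them at each end lie in any prescribed neighborhood of $M$. Such matrices preserve a cone around the dominant spectral subspace of $M$, and their inverses do the same for $M^{-1}$. As $j\to\infty$, we obtain
$$\log\|J'_{\beta^j}\|\geqslant(\lambda_+-o(1))\ell'_{\beta^j},\qquad\log\|J_{\beta^j}'^{-1}\|\geqslant(-\lambda_--o(1))\ell'_{\beta^j}.$$
Thus $\lambda_+-2\lambda_-\leqslant-c$ on every periodic orbit.

Kalinin proved that the Lyapunov exponents of a H\"older matrix cocycle over a subshift of finite type, for any ergodic measure, are limits of exponents of periodic orbits~\cite[Th.~1.4]{Ka}. Apply this to $e^{-ct}D'_t$ through a symbolic coding of the flow~\cite{Bo}. It gives $\lambda_+-2\lambda_-\leqslant-c$ for all ergodic measures. Finally, $\log(\|D'_t\|\,\|D_t'^{-1}\|^2)$ is continuous and subadditive. Its uniform growth rate is the supremum of its growth rates over ergodic measures~\cite{Sc}, so this rate is negative.
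\end{proof}

For a bunched metric, nearby points of a large sphere can be recognized from the data in~\eqref{e:directions} and~\eqref{e:jacobi}. We write $\operatorname{Exp}$ for the exponential map of the round sphere $S_x\tX$.

\begin{lemm}\label{l:distortion}
Suppose that $g$ is bunched. For every $R$ there is $R'$ such that, for $t\geqslant1$ and $v,v_1\in S_x\tX$, each of the following conditions implies the other one with $R'$ in place of $R$:
\begin{itemize}
\item[(a)] $d(\exp_xtv,\exp_xtv_1)\leqslant R$;
\item[(b)] $v_1=\operatorname{Exp}_v\omega$ for some $\omega$ with $|J_v(t)\omega|\leqslant R$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $P:S(x,t)\to S_x\tX$ be the radial projection, so that $dP=J_v(t)^{-1}$. Factor $P$ through the spheres of integer radii. By Lemma~\ref{l:derivatives}, the factors have uniformly bounded second derivatives, and their differentials have uniformly bounded inverses. The chain rule and~\eqref{e:bunching} give
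$$\|(dP)^{-1}\nabla dP\|\leqslant C\sum_{1\leqslant j\leqslant t}\|J_v(t)J_v(j)^{-1}\|\,\|J_v(j)J_v(t)^{-1}\|^2\leqslant C.$$
So the images under $P^{-1}$ of round geodesics have acceleration at most $C$ times the square of their speed. In normal coordinates of $S(x,t)$ at $\exp_x(tv)$, it follows that
$$P^{-1}\big(\operatorname{Exp}_v(J_v(t)^{-1}u)\big)=u+\cO(|u|^2)$$
for $|u|\leqslant r_0$, with uniform constants. The image of this ball has bounded diameter. By a degree argument, it also contains a ball of uniform radius if $r_0$ is small. Small intrinsic and extrinsic distances on $S(x,t)$ are uniformly comparable. This proves the lemma when $R$ is small.

For general $R$, replace $t$ by $t-s$, where $s=s(R)$ is large. The quantities in (a) and (b) become at most $C_Re^{-as}$, and the first case applies. Returning to time $t$ costs a constant depending on $s$ only. When $t\leqslant s+1$, both conditions hold with some $R'=R'(s)$.
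\end{proof}

\subsection{Recovering the group law}

For $\xi\in\partial\tX$, we write $\mathcal B_\xi(q_1,q_2)$ for the limit of $d(q_1,q)-d(q_2,q)$ as $q\to\xi$.

\begin{prop}\label{p:group}
If $g$ is bunched, there are an isomorphism $\rho:\Gamma'\to\Gamma$ and an element $\gamma_0\in\Gamma$ such that $\sigma(\beta)=\gamma_0\rho(\beta)$ for all but finitely many $\beta$.
\end{prop}

\begin{proof}
Fix $\alpha\in\Gamma'$. The points $\beta y'$ and $\beta\alpha y'$ are at a distance independent of $\beta$. So $v'_\beta$ and $v'_{\beta\alpha}$ satisfy (a) in $X'$ with $t=\ell'_\beta$ and a uniform $R$. By Lemmas~\ref{l:transfer} and~\ref{l:distortion}, they satisfy (b). By~\eqref{e:directions} and~\eqref{e:jacobi}, the vectors $v_{\sigma(\beta)}$ and $v_{\sigma(\beta\alpha)}$ satisfy (b) in $X$, hence also (a). The two lengths differ by a bounded amount. Therefore $d(\sigma(\beta)y,\sigma(\beta\alpha)y)$ is bounded, and
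$$\rho_\beta(\alpha):=\sigma(\beta)^{-1}\sigma(\beta\alpha)$$
stays in a finite set $\mathcal F\subset\Gamma$ as $\beta$ varies.

The isometry $B$ induces a homeomorphism $\psi:\partial\tX'\to\partial\tX$. By~\eqref{e:directions}, if $\beta^{-1}x'\to\xi$, then $\sigma(\beta)^{-1}x\to\psi(\xi)$. For $\gamma\in\mathcal F$, consider the closed set
$$Y_\gamma:=\left\{\xi\in\partial\tX':\ \psi(\alpha^{-1}\xi)=\gamma^{-1}\psi(\xi),\quad\mathcal B_{\psi(\xi)}(\gamma y,y)=\mathcal B'_\xi(\alpha y',y')\right\}.$$
If $\beta^{-1}x'\to\xi$ along a sequence with $\rho_\beta(\alpha)=\gamma$, then $\xi\in Y_\gamma$. Indeed, the first identity is the limit of $\sigma(\beta\alpha)^{-1}x=\gamma^{-1}\sigma(\beta)^{-1}x$. The second one is the limit of
$$\ell_{\sigma(\beta)\gamma}-\ell_{\sigma(\beta)}=\ell'_{\beta\alpha}-\ell'_\beta.$$
In particular the sets $Y_\gamma$ cover $\partial\tX'$.

These sets are disjoint. If $\xi\in Y_{\gamma_1}\cap Y_{\gamma_2}$, then $\gamma_2\gamma_1^{-1}$ fixes $\psi(\xi)$ and preserves the horosphere centered at that point and passing through $\gamma_1y$. A nontrivial deck transformation fixing a boundary point shifts these horospheres by its translation length. So $\gamma_1=\gamma_2$.

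Since $\partial\tX'$ is connected, exactly one $Y_\gamma$ is nonempty. Call this element $\rho(\alpha)$. Then $\rho(\alpha)=\psi\alpha\psi^{-1}$ on $\partial\tX$, so $\rho$ is an injective homomorphism. By compactness, $\rho_\beta(\alpha)=\rho(\alpha)$ for all but finitely many $\beta$.

Let $\alpha$ run through a finite generating set. The function $\beta\mapsto\sigma(\beta)\rho(\beta)^{-1}$ takes the same value at both ends of all but finitely many edges of the Cayley graph. The group $\Gamma'$ has one end because $\tX'\simeq\IR^n$ with $n\geqslant2$. So this function equals a constant $\gamma_0$ outside a finite set. Finally, $\sigma$ is onto. Hence the subgroup $\rho(\Gamma')$ has finite complement in $\Gamma$, and it equals $\Gamma$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:surface} and~\ref{t:pinched}}

In both cases $g$ is bunched. Replace the lift $x$ by $\gamma_0^{-1}x$. Proposition~\ref{p:group} then gives
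\begin{equation}\label{e:marked}
d(x,\rho(\beta)y)=d'(x',\beta y')\quad\text{for all but finitely many}\ \beta.
\end{equation}
Apply this to $\beta^j$, divide by $j$ and let $j\to\infty$. We find that $\rho$ preserves translation lengths. Both manifolds are aspherical, so $\rho$ is induced by a homotopy equivalence. This proves the first part of Theorem~\ref{t:pinched}.

Suppose now that $X$ is a surface, in which case $X'$ is also a surface, or that $g$ has constant curvature. The theorems of Otal and Croke~\cite{Ot,Cr} in the first case, and of Hamenst\"adt~\cite{Ha} in the second, state that an isomorphism preserving translation lengths is induced by an isometry $\Phi:\tX'\to\tX$. For nonorientable manifolds, one applies them to a finite cover. The boundary map of $\Phi$ is then $\psi$, so $\Phi$ is equivariant for the whole group.

It remains to locate the points. By~\eqref{e:marked}, $d(x,\gamma^jy)=d(\Phi x',\gamma^j\Phi y')$ for $\gamma\neq e$ and large $j$. In the limit,
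$$\mathcal B_{\xi_+}(x,\Phi x')+\mathcal B_{\xi_-}(y,\Phi y')=0,$$
where $\xi_\pm$ are the endpoints of the axis of $\gamma$. By density this holds for all $(\xi_+,\xi_-)\in\partial\tX\times\partial\tX$. Taking the maximum gives $d(x,\Phi x')+d(y,\Phi y')=0$. Hence the competitor is trivial.\qed

\appendix

\section{Exceptional pairs}\label{a:example}

The following covering construction is close in spirit to those of~\cite{Su,MM}.

\begin{prop}
There are two nonisometric hyperbolic surfaces of genus two, each with a pair of distinct points, which have the same Poincar\'e series.
\end{prop}

\begin{proof}
Let $G\backslash\mathbb H^2$ be a hyperbolic torus with two cone points of order two, so that
$$G=\langle\alpha,\beta,e_1,e_2\mid e_1^2=e_2^2=[\alpha,\beta]e_1e_2=1\rangle.$$
Choose the structure so that $\alpha$ has a very small length $\eps$, and all closed geodesics other than its iterates have length greater than $2\eps$.

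For $i=0,1$, let $\Gamma_i$ be the kernel of the homomorphism $G\to\IZ/2\IZ$ which sends $e_1,e_2$ to $1$, $\beta$ to $0$ and $\alpha$ to $i$. These groups are torsion-free. The surfaces $\Gamma_i\backslash\mathbb H^2$ have genus two and systoles $\eps$ and $2\eps$, so they are not isometric.

Let $x$ be the fixed point of $e_1$ and let $y\notin Gx$. Since $G=\Gamma_i\sqcup e_1\Gamma_i$ and $d(x,e_1\gamma y)=d(x,\gamma y)$, both Poincar\'e series are equal to $\frac12\sum_{\gamma\in G}e^{-sd(x,\gamma y)}$.
\end{proof}

In this example $y$ is arbitrary. So it is not enough to choose only one of the two points at random in Theorem~\ref{t:surface}.

\begin{thebibliography}{99}
\bibitem{BoKe} M.~Boutin and G.~Kemper, \emph{On reconstructing $n$-point configurations from the distribution of distances or areas}, Adv. in Appl. Math. \textbf{32} (2004), 709--735.
\bibitem{Bo} R.~Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. \textbf{95} (1973), 429--460.
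\bibitem{BK} K.~Burns and A.~Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 307--317.
\bibitem{CDDP} M.~Ceki\'c, B.~Delarue, S.~Dyatlov and G.P.~Paternain, \emph{The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds}, Invent. Math. \textbf{229} (2022), 303--394.
\bibitem{Ch} Y.~Chaubet, \emph{Poincar\'e series for surfaces with boundary}, Nonlinearity \textbf{35} (2022), 5993.
\bibitem{Cr} C.B.~Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.
\bibitem{CDS} C.B.~Croke, N.S.~Dairbekov and V.A.~Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3937--3956.
\bibitem{CS} C.B.~Croke and V.A.~Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology \textbf{37} (1998), 1265--1273.
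\bibitem{DR} N.V.~Dang and G.~Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, arXiv:2005.13235.
\bibitem{DDMO} J.~DeWitt, S.~Durham, J.~Marshall Reber and T.A.~O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.
\bibitem{DJ} D.~Dolgopyat and D.~Jakobson, \emph{On small gaps in the length spectrum}, J. Mod. Dyn. \textbf{10} (2016), 339--352.
\bibitem{DK} K.~Drach and V.~Kaloshin, \emph{Prevalence of sparsity for negatively curved metrics}, arXiv:2610.12351.
\bibitem{Eb} D.G.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15} (1970), 11--40.
\bibitem{GGTZ} I.~Gkioulekas, S.J.~Gortler, L.~Theran and T.~Zickler, \emph{Trilateration using unlabeled path or loop lengths}, Discrete Comput. Geom. \textbf{71} (2024).
\bibitem{GoL} S.~Gou\"ezel and T.~Lefeuvre, \emph{Classical and microlocal analysis of the X-ray transform on Anosov manifolds}, Anal. PDE \textbf{14} (2021), 301--322.
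\bibitem{GL} C.~Guillarmou and T.~Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. \textbf{190} (2019), 321--344.
\bibitem{Ha} U.~Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. \textbf{9} (1999), 90--140.
\bibitem{Hub} H.~Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. \textbf{138} (1959), 1--26.
\bibitem{Hum} T.~Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.
\bibitem{Ka} B.~Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. \textbf{173} (2011), 1025--1042.
\bibitem{LS} M.~Lassas and T.~Saksala, \emph{Determination of a Riemannian manifold from the distance difference functions}, Asian J. Math. \textbf{23} (2019), 173--200.
\bibitem{Mar} G.A.~Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer (2004).
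\bibitem{MM} H.~Masai and G.~McShane, \emph{On systoles and ortho spectrum rigidity}, arXiv:1909.09829.
\bibitem{Ot} J.-P.~Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. \textbf{131} (1990), 151--162.
\bibitem{Sc} S.J.~Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations \textbf{148} (1998), 334--350.
\bibitem{Su} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985), 169--186.
\bibitem{Vi} M.-F.~Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. \textbf{112} (1980), 21--32.
\end{thebibliography}

\end{document}
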